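\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theor}{Theorem}
\newtheorem{propo}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{defin}{Definition}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\mix}{mix}
\DeclareMathOperator{\con}{con}
\numberwithin{equation}{section}

\title{Diffusive limit for the Lorentz lattice gas at fixed density:\\
infinite trajectories and rigorous derivation\\ of the heat equation in dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We derive the heat equation from the deterministic motion of a particle among random scatterers of fixed density. The microscopic system is the Lorentz lattice gas, or mirror model, on $\ZZ^d$ with $d\ge3$. For every sufficiently small density $p$ of mirrors, we prove that a trajectory is infinite with probability at least $1-p^c$, and that the infinite trajectories converge under diffusive scaling to a non-degenerate Brownian motion. For almost every configuration of mirrors, the density of the particles on infinite trajectories converges to a solution of the heat equation. The diffusion coefficient is asymptotic, as $p\to0$, to the one predicted by the linear Boltzmann equation. Previously, diffusive behaviour was known for $d\ge4$ and up to a finite time depending on $p$.
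\end{abstract}

\noindent\textbf{Keywords:} Lorentz Gas; Mirror Model; Rigorous Derivation; Heat Equation; Invariance Principle; Recollisions; Renormalization

\tableofcontents

\section{Introduction}

A derivation of a linear Boltzmann equation from a Lorentz gas, such as the one given by Dolmaire and Nota \cite{DN} for inelastic collisions, covers a bounded number of mean free times in a limit where the scatterers occupy a vanishing fraction of space. A conductor has a fixed density of scatterers and is observed over arbitrarily many mean free times. The problem behind the kinetic theory of the Lorentz gas is to prove diffusion in this second regime, where recollisions are certain to occur.

We solve this problem for the Lorentz lattice gas in every dimension $d\ge3$. Fix a small density $p$ of scatterers, and start a cloud of non-interacting particles with macroscopic profile $\rho_0$. We show that, for almost every configuration of scatterers, the density of the cloud converges under diffusive scaling to
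\begin{equation}\label{heat}
(1-\theta)\rho_0(x)+\theta\rho(t,x),\qquad\text{where}\quad \partial_t\rho=\kappa\Delta\rho,\quad\rho(0,\cdot)=\rho_0 .
\end{equation}
Here $\kappa>0$, and $\theta$ is the probability that a trajectory is infinite, which is close to $1$. The result concerns elastic scattering on the lattice. It does not cover Poisson distributed hard spheres, nor the inelastic law of \cite{DN}.

\paragraph{State of the art on the Lorentz gas.}
The Boltzmann--Grad limit is due to Gallavotti \cite{Ga}, Spohn \cite{Sp}, and Boldrighini, Bunimovich and Sinai \cite{BBS}. Diffusion has been obtained by letting the time diverge while the density vanishes \cite{BNPP,LT,To}. For spheres of radius $r$ and unit mean free path in $\RR^3$, Lutsko and T\'oth \cite{LT} reach times $o((r|\log r|)^{-2})$. At fixed density, the classical result is that of Bunimovich and Sinai \cite{BS} for periodic planar scatterers with finite horizon. The obstacles met with random scatterers are discussed in \cite{AL,DL,De}.

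\paragraph{The Lorentz lattice gas.}
The mirror model goes back to Ruijgrok and Cohen \cite{RC}. It has neither noise nor hyperbolicity, which makes it a test case for the microscopic origin of Fick's law \cite{CL}. In the plane all trajectories are expected to close; see \cite{BT,KS} for what is known. For $d\ge3$ and small $p$, it is a well-known conjecture that infinite trajectories exist and diffuse.

The closest result we know is due to Elboim, Gloria and Hern\'andez \cite{EGH}. For $d\ge4$ they prove diffusive behaviour up to times which exceed any fixed power of $1/p$, but are finite for each $p$. For the related interchange process, Elboim and Sly \cite{ES} obtained infinite cycles for $d\ge5$ by a multiscale induction. These works exploit the scarcity of intersections between random walks in high dimension. Theorem~\ref{main} below removes the restriction on time and includes $d=3$.

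\paragraph{Formal derivation of the heat equation.}
If recollisions are ignored, the velocity is resampled with probability $p$ at each step, uniformly among the $2d-1$ directions that do not reverse it. The law of this \emph{Boltzmann walk} solves the linear Boltzmann equation of the lattice. Its velocity correlation at time $n$ is $\varrho^n$, with $\varrho=1-p\frac{2d-2}{2d-1}$. The Green--Kubo formula then gives
\begin{equation}\label{kB}
\kappa_B=\frac1{2d}\,\frac{1+\varrho}{1-\varrho}=\frac1{2d}\Big(\frac{2d-1}{p(d-1)}-1\Big).
\end{equation}

\paragraph{The difficulties concerning the derivation at fixed density.}
Recollisions occur at a positive rate, and in dimension three a trajectory meets its past on every scale. To study a time scale $T$, we freeze all mirrors except a random set of density about $1/T$. A diffusive trajectory of duration $T$ meets $O(1)$ of the remaining mirrors, while the region it explores contains at least of order $T^{d/2-1}$ of them. For $d\ge3$, recollisions with these mirrors are rare, so a kinetic approximation is available at every scale.

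The work consists in propagating, from scale to scale, the properties of the graph that the frozen trajectories draw between the unfrozen mirrors. We borrow several ideas:
\begin{itemize}
\item the preservation of cuts under random sampling, from Karger \cite{Ka};
\item forward and backward martingales, from Lyons and Zheng \cite{LZ};
\item gradient bounds from entropy, as in \cite{BDKY};
\item expansion around a Gaussian fixed point, as in \cite{BK,BZ};
\item the ``dangerous'' events of Beck \cite{Be}.
\end{itemize}
The use of a multiscale induction to control how often two pieces of trajectory meet is in the spirit of \cite{ES}.

\paragraph{Plan of the paper.}
Section~\ref{S2} contains the model, the theorem and the induction hypothesis. Section~\ref{S3} draws consequences from this hypothesis, and Section~\ref{S4} proves the induction step. Section~\ref{S5} completes the proof. The first scales are treated in the appendix.

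\paragraph{Notations.}
We set $q=2d$ and $Q(z,r)=z+[-r,r]^d$. The constants $C,c>0$ depend only on $d$. We omit integer parts when they play no role. We use the Chernoff and Azuma--Hoeffding bounds, and McDiarmid's inequality \cite{Mc}: if $Z$ is a function of independent variables, and changing the $i$-th variable changes $Z$ by at most $c_i$, then $\PP(|Z-\EE Z|>u)\le2\exp(-2u^2/\sum c_i^2)$.

\section{Model, main results and strategy}\label{S2}

\subsection{The model}

A \emph{pairing} at $x\in\ZZ^d$ is a partition of the $q$ edges at $x$ into $d$ pairs. Let $U_x$ be uniform on $[0,1]$ and let $\pi_x$ be a uniform pairing, all these variables being independent. The site $x$ is a \emph{mirror} if $U_x\le p$, and it then carries the pairing $\pi_x$. At any other site, opposite edges are paired.

A particle that reaches a site along an edge leaves it along the paired edge. This defines a time-reversible bijection $\Phi$ of the directed edges. The edges of $\ZZ^d$ are thereby partitioned into \emph{trails}, each closed or bi-infinite. A \emph{segment} is a finite piece of a trail with distinct edges, and its \emph{length} is its number of edges.

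The position $x(e)$ of an edge, directed or not, is its lexicographically smaller endpoint. We put $X^e_n=x(\Phi^ne)$ and interpolate linearly in time. The length of the trail through $e$ is denoted by $\Lambda(e)\le\infty$.

\subsection{Main result}

\begin{theor}[Derivation of the heat equation at fixed density]\label{main}
Let $d\ge3$. There are $p_0,c>0$ such that the following holds for every $0<p<p_0$.
\begin{enumerate}
\item[(i)] We have $\theta:=\PP(\Lambda(e)=\infty)\ge1-p^c$, and $\PP(t\le\Lambda(e)<\infty)\le t^{-c}$ for all $t\ge1$.
\item[(ii)] There is $\kappa>0$, with $|\kappa/\kappa_B-1|\le p^c$, such that for almost every configuration, every $\rho_0\in\mathcal C_c(\RR^d)$ and every bounded continuous $F$ on $\mathcal C([0,\infty),\RR^d)$,
\begin{equation}\label{quenched}
\frac1{qN^d}\sum_e\rho_0\Big(\frac{x(e)}N\Big)F\Big(\frac{X^e_{N^2\cdot}}N\Big)
\xrightarrow[N\to\infty]{}
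\int\rho_0(x)\Big[\theta\,\EE F(x+\sqrt{2\kappa}\,\mathsf B)+(1-\theta)F(x)\Big]dx .
\end{equation}
The sum runs over directed edges, $\mathsf B$ is a standard Brownian motion, and $F(x)$ is the value of $F$ on the constant path.
\item[(iii)] Under $\PP(\,\cdot\mid\Lambda(e)=\infty)$, the process $N^{-1}(X^e_{N^2\cdot}-X^e_0)$ converges in law to $\sqrt{2\kappa}\,\mathsf B$.
\end{enumerate}
\end{theor}

Choosing $F$ to depend on a single time gives \eqref{heat}.

\subsection{Strategy of the proof}

\subsubsection{The main ideas and objects behind the proof}

\paragraph{Scales.} We fix positive exponents
\[
\delta\ll\epsilon\ll a\ll\beta\ll\zeta\ll\gamma\ll\alpha\ll1 .
\]
Each is chosen small in terms of $d$ and of those to its right. In particular $\delta\ll a\epsilon$ and $a\ll\beta\zeta$. The density $p$ is chosen last. The \emph{scales} are $T_n=p^{-(1+a)^n}$, $n\ge0$. To a scale $T$ we attach
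\[
m=T^\delta,\quad\tau=T^{1+\epsilon},\quad R=T^2,\quad L\simeq\sqrt{T/p},\quad h\simeq\sqrt{T/p}\;T^{-3\beta},\quad\eta=4(pT)^{-\beta},
\]
where $\simeq$ means rounding to a power of $2$. Primes indicate the quantities attached to a scale $T'$. The assumption $d\ge3$ enters essentially through $L^d\ge T^{3/2}$.

\emph{Boxes} and \emph{cells} are the dyadic cubes of side $L$ and $h$ respectively. For a box $B$, we write $B^*$ for the union of the $3^d$ boxes equal or adjacent to it. A \emph{small cube} is any cube of volume $T^{1+\gamma}$ centred at a site. A trail, or an edge on it, is \emph{long} (or $T$-long) if the trail has length at least $\tau$, and \emph{short} otherwise.

\paragraph{Switches.} A site $x$ is \emph{marked} at scale $T$ if $U_x\le1/T$. A marked site $x$ is a \emph{switch} unless some trail leaving $x$ returns to $x$ within $T^{3/2}$ steps without meeting another marked site. A switch at one scale is a switch at all smaller scales.

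An \emph{arc} is a segment whose endpoints are switches. A \emph{link} is an arc with no switch in its interior. The switches and the links form a multigraph $H_T$, which is $q$-regular wherever (P1) below holds. A union of arcs is viewed as a subgraph of $H_T$. Its \emph{rank} is the dimension of its cycle space, and its \emph{branch vertices} are its vertices of degree at least $3$.

Let $\cF_T$ be generated by the marked set, the set of switches, and the pairings at all other sites. The set of switches is determined by the marked set and the pairings at unmarked sites. Therefore
\begin{equation}\label{fresh}
\text{given $\cF_T$, the variables $TU_x$ and $\pi_x$ at the switches are independent and uniform.}
\end{equation}
The \emph{noisy dynamics} $P$ is the Markov chain on directed edges that follows $\Phi$, except that at each visit to a switch it leaves by a uniform choice among the $q-1$ other edges. It is doubly stochastic. By \eqref{fresh}, a path that crosses no switch twice has the same probability under $P$ as under the true dynamics conditioned on $\cF_T$.

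\paragraph{Colourings.} Let $\sigma$ colour the undirected edges with $0$ and $1$. A site is \emph{mixed} if two edges paired there have different colours, or if it is a switch whose edges do not all have the same colour. Let $\mix_T(\sigma;A)$ be the number of mixed sites in $A$, and let
\[
\Osc_T(\sigma;A)=\sum_{\text{boxes }B\text{ meeting }A}\ \min_{i=0,1}\#\{\text{long edges in $B^*$ of colour }i\}.
\]

\paragraph{The transition kernel.} For $x\in\RR^d$, choose $e$ uniformly among the long directed edges in the cell of $x$. Let $\mathsf g\ge1$ be an independent geometric variable of mean $T$. We define $W_T(x,y)$ as $h^{-d}$ times the probability that $X^e_{\min(\mathsf g,\tau)}$ lies in the cell of $y$. The configuration is fixed in this definition.

Let $Y_\Sigma$ be the convolution kernel of $(1-\nabla\cdot\Sigma\nabla)^{-1}$. We compare $W_{T_n}$ with $Y_{\Sigma_n}$, where $\Sigma_n=T_n\kappa_n$ is a deterministic symmetric matrix. We take $\kappa_n=\kappa_B I$ if $n=0$ or $T_{n-1}^{1-\zeta}<T_0$. The other $\kappa_n$ are defined in Section~\ref{S44} and satisfy
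\begin{equation}\label{kappa}
p\,|\kappa_{n+1}-\kappa_n|\le T_n^{-\beta\zeta/2}.
\end{equation}

\begin{defin}[Good scale]
The scale $T=T_n$ is \emph{good at} $z\in\ZZ^d$ if the following holds for all segments, small cubes and cells that meet $Q(z,R)$.
\begin{enumerate}
\item[(P1)] A segment with no switch in its interior has length less than $\tau$ and diameter at most $LT^\epsilon$.
\item[(P2)] Consider a union of at most $m$ arcs, each of length at most $T^{1+\gamma}$. If all its components have a vertex in one small cube $\Delta$, then its rank is at most $m/2$.
\item[(P3)] Every colouring satisfies $\Osc_T(\sigma;Q(z,R))\le m\tau\,[1+\mix_T(\sigma;Q(z,2R))]$.
\item[(P4)] In each cell the proportion of long edges is at least $\frac12+T^{-\beta}$, and for $x$ in the cell, $\int|W_T(x,y)-Y_{\Sigma_n}(x-y)|\,dy\le\eta$.
\end{enumerate}
The scale is \emph{very good at} $z$ if the same holds for the segments, small cubes and cells that meet $Q(z,2R)$, with these improvements:
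\begin{itemize}
\item in (P1) and (P3), the upper bounds are divided by $m$;
\item in (P2), the union consists of at most $2m$ edge-disjoint arcs, up to $\sqrt m$ of its components may miss $\Delta$ provided they meet $Q(z,2R)$, and the rank is at most $m/4$;
\item in (P4), $T^{-\beta}$ and $\eta$ are replaced by $2T^{-\beta}$ and $\eta/2$.
\end{itemize}
\end{defin}

Both events depend only on the configuration in $Q(z,T^3)$. Property (P2) limits recollisions, and (P3) is an $L^1$ Poincar\'e inequality.

\subsubsection{The steps of the proof of Theorem \ref{main}}

\begin{propo}[Induction step]\label{step}
Let $n\ge0$ and $z\in\ZZ^d$. Consider the event that every scale $T_i$ with $T_n^{1/2}\le T_i<T_n$ is good at every site of $Q(z,T_n^3)$, while $T_n$ is not very good at $z$. Its probability is at most $\exp(-T_n^{\delta/10})$.
\end{propo}

\begin{propo}[All scales are good]\label{all}
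There is $\delta'=\delta'(d)>0$ such that, for all $n$ and $z$, the scale $T_n$ is good at $z$ with probability at least $1-\exp(-T_n^{\delta'})$.
\end{propo}

We prove Proposition~\ref{step} by establishing (P1), (P2), (P4) and (P3) at the new scale, in this order. A union bound cannot turn it into Proposition~\ref{all}, because the probability of failure would never decrease. Instead we resample the few places where an old scale is bad, and apply Proposition~\ref{step} to the repaired configuration. The margin between ``very good'' and ``good'' then allows us to undo the repair. The theorem follows from (P4) and an approximate Markov property, Proposition~\ref{markov}.

\section{Properties of the good scales}\label{S3}

In Sections~\ref{S3} and~\ref{S4}, an event is \emph{negligible} if its probability is at most $T^C\exp(-T^{\delta/5})$, where $T$ is the largest scale involved. We work inside a cube of polynomial size on which the earlier scales are good, and we discard negligible events as they arise. The first lemma does not require goodness.

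\begin{lemma}[Marked sites]\label{marks}
Outside a negligible event, the following holds.
\begin{enumerate}
\item[(a)] A segment of length at most $T$ contains at most $m$ marked sites. A segment of length at least $\sqrt m\,T$ contains at least three.
\item[(b)] A cube of volume $V\ge T^{1+\gamma}$ contains at most $2V/T$ marked sites.
\item[(c)] Join two marked sites when a segment of length at most $T/m$ connects them. The resulting clusters have at most $m$ sites.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal the sites one at a time along a trail. Each new site is marked with probability $1/T$, independently of those already revealed, and a segment crosses a site at most $d$ times. So (a) and (b) are binomial estimates. A cluster with more than $m$ sites requires finding $m$ marks among the first $qT$ sites explored, which has probability at most $q^m/m!$. We conclude by a union bound.
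\end{proof}

A switch is \emph{$\ell$-recurrent} if some trail leaving it returns to it in fewer than $\ell$ steps. Such a closed arc is called a \emph{witness}.

\begin{lemma}[Recollisions are sparse]\label{sparse}
Let $T$ be good and $T\le\ell\le T^{1+\gamma}$.
\begin{enumerate}
\item[(a)] A union of two arcs of length at most $T^{1+\gamma}$ has at most $Cm$ branch vertices.
\item[(b)] On a trail of length at least $\ell$, a segment of length at most $T^{1+\gamma}$ contains at most $Cm$ $\ell$-recurrent switches.
\item[(c)] The density of $\ell$-recurrent switches in a small cube is at most $Cm^2\ell\,T^{-2-\gamma}$.
\item[(d)] A connected subgraph of $H_T$ made of short trails has at most $2m^2T^\epsilon$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
A connected graph of rank $r$ with $l$ leaves has at most $2r+l$ branch vertices. So (P2) gives (a).

For (b), start from the longest arc in the segment. Add witnesses of its recurrent switches one at a time, as long as one of them contains a new link. Each addition raises the rank, so by (P2) the process stops after at most $m/2$ additions. The final graph contains all these witnesses and has at most $Cm$ branch vertices. Suppose a recurrent switch interior to the arc had degree $2$ in this graph. Its witness would leave and return along two paired edges, and the trail would be closed with length less than $\ell$. This proves (b).

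For (c), the same procedure covers the recurrent switches of a small cube by at most $m$ witnesses. Each has at most $2m\ell/T$ vertices by Lemma~\ref{marks}(a). For (d), each additional closed trail raises the rank, so there are at most $m$ of them.
\end{proof}

\begin{lemma}[Spreading in $H_T$]\label{spread}
Let $T$ be good and $j=2\lceil T^{7\epsilon}\rceil$. There is a deterministic $j_0\in[2,j]$ with the following property. If the component of a switch $u$ has at least $j/2$ vertices, then for each $u'$ there are at most $(q-1)^{j_0-1}T^{-1/5}$ non-backtracking paths of $j_0$ links from $u$ to $u'$.
\end{lemma}

\begin{proof}
Let $S$ be a connected set of at most $v=T^{1/4}$ switches, with $b$ links leaving it. We claim that
\begin{equation}\label{iso}
\#S\le T^{3\epsilon}(1+b).
\end{equation}
Give colour $1$ to the links with an endpoint in $S$, and colour $0$ to all other edges. There are at most $b$ mixed sites. At most $qv\tau\ll L^d$ edges have colour $1$, so by (P4) this colour is the minority among the long edges of every $B^*$. By (P3), at most $m\tau(1+b)$ long edges have colour $1$. They form closed long trails and at most $qb$ further segments. Hence at most $Cm^2T^\epsilon(1+b)$ switches of $S$ lie on long trails.

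The other switches of $S$ form connected pieces whose size is bounded by Lemma~\ref{sparse}(d). Each piece is adjacent to one of the switches just counted, or has a link leaving $S$, or equals $S$. This proves \eqref{iso}.

In the component of $u$, every set $S$ of at most $v$ vertices therefore has at least $\phi\,\#S$ links leaving it, with $\phi=T^{-3\epsilon}/2$. Let $A$ be the lazy simple random walk on $H_T$, and let $f$ be a probability vector. Cheeger's inequality applied to $(f-1/v)_+$, whose support has at most $v$ points, gives
\[
\|f\|_2^2-\|Af\|_2^2\ge\langle f,(1-A)f\rangle\ge c\phi^2\big(\|f\|_2^2-2/v\big).
\]
Iterating $j/2$ times from a point mass and using the symmetry of $A$, we get $A^j(u,u')\le3/v$.

Lifting to the $q$-regular tree shows that $A^j=\sum_{i\le j}w_iN_i$, where $N_i$ is the $i$-step non-backtracking kernel and $(w_i)$ is a probability vector depending only on $q$ and $j$. Choose $j_0$ with $w_{j_0}\ge1/(j+1)$. Since $w_0$ and $w_1$ are exponentially small, $j_0\ge2$. Then $qN_{j_0}(u,u')\le3q(j+1)/v\le T^{-1/5}$.
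\end{proof}

\begin{lemma}[Stability]\label{stable}
If $T$ is very good at $z$, it remains good at $z$ after any modification of the configuration at no more than $m^{1/4}$ sites.
\end{lemma}

\begin{proof}
Put $b=m^{1/4}$. The switch status can change only at a modified site, or at the first marked site on a trail leaving a modified site. So at most $Cb$ sites are affected. At most $Cb\tau$ edges pass from long to short or conversely, and at most $Cb\tau$ directed edges have their first $\tau$ steps altered. This gives (P3), and also (P4) because $h^d\ge T^{1.4}$. A new segment without switches splits into at most $Cb$ old ones, which gives (P1).

For (P2), trim the arcs so that they are edge-disjoint, and delete the at most $Cb$ links containing an affected site. This lowers the rank by at most $Cb$. What remains is a union of at most $m+Cb$ old arcs, with at most $Cb\le\sqrt m$ components missing $\Delta$.
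\end{proof}

\section{Passage from one scale to the next}\label{S4}

We prove Proposition~\ref{step}. When the earlier scale needed by an argument does not exist, the property in question is proved in the appendix.

\subsection{Length and diameter of the links}

Let $T$ and $T'=kT$ be consecutive scales, so that $k=T^a$. Every fixed power of $m$ is much smaller than $k^\epsilon$. We prove the improved form of (P1) at scale $T'$.

An arc of $H_T$ with $m^3k$ links has length at least $mT'$, by Lemma~\ref{marks}(a). By Lemma~\ref{sparse}(b), its interior contains at least $cm^3k$ switches that are not $mT'$-recurrent. By \eqref{fresh}, outside a negligible event one of them is marked at scale $T'$, for every such arc. This site is a switch at scale $T'$, because a trail needs at least $mT'$ steps to return to it and meets another mark on the way.

Consequently, a segment with no interior switch of scale $T'$ is covered by $m^3k+2$ links of $H_T$, unless it contains no switch of scale $T$ at all. In both cases its length is less than $\tau'/m'$.

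To bound its diameter, consider a non-backtracking path $w$ in $H_T$ whose links have displacements $\xi_1,\dots,\xi_n$. Let $A_i$ be the sum of the displacements of the $q$ links leaving the switch between the $i$-th and the $(i+1)$-th link. Under the noisy dynamics,
\[
\mathcal M(w)=\sum_{i<n}\Big(\xi_{i+1}-\frac{A_i+\xi_i}{q-1}\Big)
\]
is a martingale with increments at most $2LT^\epsilon$. If $\bar w$ is the reversed path, then
\[
\mathcal M(w)-\mathcal M(\bar w)=\frac{q-2}{q-1}\sum_{i<n}(\xi_i+\xi_{i+1}).
\]
By \eqref{fresh} and Azuma's inequality, outside a negligible event we have $|\mathcal M|\le m\sqrt{m^3k}\,LT^\epsilon$ on every arc with at most $m^3k+2$ links that crosses no switch twice. The reverse of such an arc is again such an arc, so its displacement obeys the same bound up to a constant. By Lemma~\ref{sparse}(a), any arc with at most $m^3k+2$ links splits into $Cm$ arcs of this kind. Its diameter is thus at most $m^4\sqrt k\,LT^\epsilon\le L'T'^{\epsilon}/m'$.

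\subsection{Elimination of the recollisions}

We prove the improved form of (P2) at scale $T'$. We use an earlier scale $T$ with $T'^{1-2\alpha}\le T\le T'^{1-\alpha}$. Set
\[
K=T'/T,\qquad M=m',\qquad r=\lceil M/10\rceil,\qquad s=M^5j,
\]
where $j$ is attached to $T$ by Lemma~\ref{spread}. All arcs below lie in $Q(z,5R')$.

A \emph{family} consists of at most $2M$ edge-disjoint arcs of $H_T$, with at most $K^2$ links each, and of a root in each component of their union $\Gamma$. All the roots except at most $\sqrt M$ must lie in one small cube $\Delta$ of scale $T'$. By Lemma~\ref{marks}, $\Delta$ contains at most $K^2$ switches of scale $T$, and every union of arcs occurring in the improved (P2) at scale $T'$ defines a family. A sub-arc is \emph{free} if its interior vertices have degree $2$ in $\Gamma$ and are not roots.

\paragraph{Step 1: cycles through free sub-arcs.}
\emph{Outside a negligible event, no family has $r$ edge-disjoint free sub-arcs of $j$ links whose joint removal does not increase the number of components.}

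Given such sub-arcs, keep $j_0$ consecutive links of each and remove only those. What remains is a union $\Gamma_0$ of at most $2M+r$ arcs. Order them so that each contains a root or meets an earlier one. Each arc is then specified by this root or meeting point, an edge there, and a number of links on each side. A meeting point is specified by its index along the earlier arcs, and so are the endpoints $u_i,u_i'$ of the removed pieces. There are at most $T^{C\sqrt M}K^{CM}$ such descriptions.

Fix a description, condition on $\cF_T$, and reveal the pairings at the vertices of $\Gamma_0$. This determines the $u_i$ and $u_i'$. The removed pieces cross distinct switches whose pairings have not been revealed. So each given choice of these $r$ paths has conditional probability at most $(q-1)^{-r(j_0-1)}$.

The conclusion of Lemma~\ref{spread} is an $\cF_T$-measurable event. It applies to each $u_i$, since a free sub-arc of $j$ links has $j-1$ distinct interior vertices. The total probability is at most $T^{C\sqrt M}K^{CM}T^{-r/5}\le e^{-M}$, because $\alpha$ is small.

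\paragraph{Step 2: free sub-arcs exist.}
\emph{In the union of at most two edge-disjoint arcs with at most $K^2$ links each, every sub-arc of at most $s$ links contains at most $M^3$ branch vertices.}

We argue by induction on the total number of links. Deleting an end link changes only two degrees. So every sub-arc of $s$ links has at most $M^3+2$ branch vertices, and therefore contains a free sub-arc of $j$ links.

Suppose that a sub-arc $I$ of at most $s$ links has more than $M^3$ branch vertices. Cut the rest of the two arcs into windows of $s$ links. Since $s\tau\le T^{1+\gamma}$, Lemma~\ref{sparse}(a) shows that at least $cM^2$ windows meet $I$. Keeping every second such window, we find $r$ edge-disjoint sub-arcs outside $I$, each with at least $s$ links and with both ends on $I$. Remove a free sub-arc of $j$ links from each. All the remaining pieces stay attached to $I$, which contradicts Step 1. This completes the induction.

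Applying the result to each pair of arcs of a family, we see that every sub-arc of $s$ links contains at most $CM^4$ branch vertices and roots. Hence it contains a free sub-arc of $j$ links.

\paragraph{Step 3: few new links are brief.}
Call a link of $H_{T'}$ \emph{brief} if its length is at most $s\tau$. \emph{Outside a negligible event, each union of arcs occurring in the improved (P2) has at most $M/10$ brief links.}

In this step, marks refer to scale $T'$. A brief link contains two distinct marks. If its endpoints coincide, this follows from the definition of a switch.

Specify each arc only by a root or a mark on an earlier arc, together with an edge there, and extend it by $T'^{1+\gamma}$ steps on both sides. By Lemma~\ref{marks}, the extended arcs and $\Delta$ contain at most $n_0=CM^2T'^{\gamma}$ marks. So there are at most $T'^{5\gamma M}$ descriptions.

Fix a description and reveal, one site at a time, the cube $\Delta$ and then the extended arcs. Whenever a mark is found, first follow its $q$ trails for $s\tau$ steps, and do the same recursively for the marks found in this way. Call these marks \emph{secondary}. Of the two marks on a brief link, the one found later is secondary. Moreover, a mark lies on at most $q$ links. The probability of finding $u=M/(10q)$ secondary marks is at most
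\[
\big((n_0+u)\,qs\tau/T'\big)^u\le K^{-u/2}.
\]
Since $\gamma\ll\alpha$, the sum over all descriptions is negligible.

\paragraph{Conclusion.}
Suppose that a union $\Gamma'$ as in the improved (P2) has rank larger than $M/4$ in $H_{T'}$. By Step 3, at least $r$ of the links outside a spanning forest of $\Gamma'$ are not brief. Each of them consists of at least $s$ links of $H_T$, so by Step 2 it contains a free sub-arc of $j$ links. Removing these sub-arcs disconnects nothing, which contradicts Step 1.

\subsection{An approximate Markov property}

Let $t$ be a scale with $t^{1-\zeta}\ge T_0$, and let $T$ be the largest scale not exceeding $t^{1-\zeta}$. In this subsection, $h$ and the cells refer to $t$, while $m,\tau,L$ and the switches refer to $T$. Let $\mathsf g_1,\mathsf g_2,\dots$ be independent geometric variables of mean $t$.

\begin{propo}\label{markov}
Suppose that $T$ is good. Outside a negligible event, the following holds for $u\in\{t,t^{1+a}\}$.
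\begin{enumerate}
\item[(a)] In each cell, the proportion of $u$-long edges is within $T^{-\gamma/2}$ of the proportion of $T$-long edges. It is also within $t^{-3\beta}$ of a deterministic constant.
\item[(b)] Fix a cell, an integer $i\le t^{3a}$, and a function $F$ of $i$ cells with $|F|\le1$. Choose $e$ uniformly among the $u$-long directed edges of the cell, and evaluate $F$ on the cells of $X^e_{\mathsf g_1+\dots+\mathsf g_l}$, $1\le l\le i$. Outside a further event of probability $\exp(-T^{1/4})$, the mean over $e$ and the $\mathsf g_l$ is within $t^{-2\beta}$ of the mean of $F$ under the Markov chain with kernel $W_t$.
\end{enumerate}
\end{propo}

\begin{proof}
Let $\mu$ be the uniform law on the directed edges of the cell that lie on links. This law is $\cF_T$-measurable, and $\mu\le h^{-d}$ by (P1) and (P4). Put $\ell=t^{1+4a}$, and let $V$ be the cube of radius $LT^{4\zeta}$ around the cell. A path \emph{fails} if, in its first $\ell$ steps, it leaves $V$ or crosses a switch twice.

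\emph{Failures are rare.} By (P1) and Lemma~\ref{marks}(a), a true path does not leave $V$ in $\ell$ steps. If it fails, it therefore meets an $\ell$-recurrent switch of $V$. Each switch is met by at most $q\ell$ of the paths. By Lemma~\ref{sparse}(c), the failing starting edges have $\mu$-measure at most $T^{-\gamma+C\zeta}\le T^{-\gamma/2}$.

An edge that lies on a link and is not $u$-long fails. This gives the first part of (a). By (P1), whether an edge is $T$-long is decided within distance $LT^{3\epsilon}\le ht^{-\zeta/3}$. The corresponding local indicators form a stationary field with finite range of dependence. Hoeffding's inequality gives the second part of (a).

\emph{Comparison with the noisy dynamics.} Let $Z$ be the mean of $F\mathbf 1_{\{\text{no failure}\}}$ for the true dynamics started from $\mu$. By \eqref{fresh}, $\EE[Z\mid\cF_T]$ is the same mean for $P$. The variable $Z$ depends on at most $2|V|/T$ unrevealed pairings, and each changes it by at most $C\ell h^{-d}$. The sum of the squares of these changes is at most
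\[
T^{1+C\zeta}L^{-d}\le T^{-1/2+C\zeta}.
\]
By McDiarmid's inequality, $|Z-\EE[Z\mid\cF_T]|\le T^{-\gamma}$ outside an event of probability $\exp(-T^{1/3})$.

The choice $F=1$ shows that the noisy dynamics fails with probability at most $2T^{-\gamma/2}$. So the true and noisy means of $F$ differ by at most $CT^{-\gamma/2}$. The cube $V$ contains only $T^{C\zeta}$ cells. A union bound over all sets of these cells shows that $W_t$ is within $CT^{-\gamma/2}$, in total variation, of the noisy transition kernel between cells.

Now put
\[
g=\sum_{n\ge0}\tfrac1t\big(1-\tfrac1t\big)^n\mu P^n,\qquad f=gP .
\]
Then $f$ is the noisy law at time $\mathsf g_1$, and $g=\frac1t\mu+(1-\frac1t)f$. Also $g\le h^{-d}$, since $P$ is doubly stochastic. Let $\Pi$ spread the mass of each cell uniformly over its directed edges on links. It remains to prove
\begin{equation}\label{flat}
\|f-\Pi f\|_1\le t^{-3\beta+2\epsilon}.
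\end{equation}
Indeed, inserting $\Pi$ at each of the $i$ sampling times then proves (b), because $a\ll\beta$. The mass of $g$ at distance more than $2\ell$ from the cell is smaller than any power of $1/t$, and we disregard it.

\emph{A gradient bound.} Let
\[
G=\sum_{P(e,e')>0}|g(e)-g(e')|,\qquad S=\sum_{e\text{ entering a switch}}g(e).
\]
The Shannon entropy $\mathcal H$ is concave, so
\[
\sum_{e,e'}P(e,e')\,g(e)\log\frac{g(e)}{f(e')}=\mathcal H(f)-\mathcal H(g)\le\frac{\mathcal H(f)}t\le\frac{C\log t}t .
\]
The left side is a relative entropy, and it dominates $\sum P(e,e')(\sqrt{g(e)}-\sqrt{f(e')})^2$. The terms of the last sum vanish away from the switches. By Cauchy--Schwarz and $\|f-g\|_1\le2/t$,
\begin{equation}\label{GS}
G\le C\sqrt{S\log t/t}+C/t .
\end{equation}

At a switch, the transitions of $P$ connect all $2q$ incoming and outgoing edges. So their $g$-values differ by at most the part of $G$ at that switch. Group the switches into clusters joined by links of length at most $T/m$. By Lemma~\ref{marks}(c), each cluster has at most $m$ switches.

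If a cluster has an incident link longer than $T/m$, some edge of that link carries at most $m/T$ times the mass of the link. The values of $g$ on the cluster exceed this value by at most the local part of $G$. If a cluster has no such link, it is a whole component made of short trails, and it carries mass only if it meets the initial cell. By Lemma~\ref{sparse}(c), these components contribute at most $1/T$ to $S$. Altogether $S\le Cm^2(1/T+G)$. With \eqref{GS}, this gives
\[
G\le m^2(tT)^{-1/2}.
\]

\emph{Proof of \eqref{flat}.} Let $\hat g$ be the average of $g$ over the two orientations of each edge. Comparing both orientations with the end of their link gives $\|g-\hat g\|_1\le C\tau G$. Apply (P3) to the level sets of $\hat g$ and integrate over the level. If $c_B$ is a median of $\hat g$ over the long edges of $B^*$, we obtain
\[
\sum_B\ \sum_{e\in B^*\text{ long}}|\hat g(e)-c_B|\le m\tau\,(h^{-d}+CG).
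\]
Half of the edges of each box are long, so the same bound holds, up to a constant, for the sum of $L^d|c_B-c_{B'}|$ over adjacent boxes. The discrete $L^1$ Poincar\'e inequality on the boxes of a cell costs a factor $Ch/L$. Short trails and the cells outside $V$ contribute at most $CT^{-\gamma/2}$. Hence
\[
\|g-\Pi g\|_1\le C\frac hL\,m\tau\,\big(h^{-d}+m^2(tT)^{-1/2}\big)+CT^{-\gamma/2}\le Cm^3T^\epsilon t^{-3\beta},
\]
which implies \eqref{flat}.
\end{proof}

\subsection{Comparing the transition kernel with the resolvent of the heat equation}\label{S44}

We keep the previous setting, with $t=T_n$, and prove the improved (P4) at scale $t'=kt$, where $k=t^a$. The bound on the proportion of long edges follows from Proposition~\ref{markov}(a).

Write $W=W_t$, $Y=Y_{\Sigma_n}$, $Y'=Y_{k\Sigma_n}$ and $\eta=4(pt)^{-\beta}$. Since $pt\ge t^\zeta$, we have $t^{-\beta}\le\eta\le4t^{-\beta\zeta}$. Errors are measured in the norm $\|A\|=\sup_x\int|A(x,y)|\,dy$. All the kernels below give negligible weight to distances larger than $t^2$, so we may restrict $x$ to the good region.

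\paragraph{Linearization.}
A geometric sum of geometric variables is geometric. So, with
\[
\varphi(A)=\sum_{i\ge1}\tfrac1k\big(1-\tfrac1k\big)^{i-1}A^i,
\]
Proposition~\ref{markov}, applied to all sets of final cells in $V$, shows that $W_{t'}$ equals $\varphi(W)$ averaged over the new cells, up to $O(t^{-2\beta})$. The Fourier transform gives $\varphi(Y)=Y'$ and $(1-(1-\frac1k)Y)^{-1}=I+(k-1)Y'=:J$. By the resolvent identity,
\begin{equation}\label{lin}
\varphi(W)=Y'+k^{-1}J(W-Y)J+O(k^2\eta^2).
\end{equation}

Put $r=\sqrt{t/p}\;t^{3\epsilon}$, $s=\sqrt{t'/p}$ and $u=r/s=t^{3\epsilon}k^{-1/2}$. By (P1) at scale $t$ and Lemma~\ref{marks}(a), $W$ has range at most $r$. Let $E=(W-Y)\mathbf 1_{|x-y|\le r}$, and define an operator $\cD$ by
\[
\langle f,\cD g\rangle=-\frac12\iint E(x,y)\,(f(x)-f(y))\,(g(x)-g(y))\,dx\,dy .
\]
Time reversal and Proposition~\ref{markov}(a) give $W(x,y)=W(y,x)(1+O(t^{-3\beta}))$. Since $W$ and $Y$ are stochastic, $\|W-Y-\cD\|\le Ct^{-3\beta}$. The row and column integrals of $|E|$ are at most $2\eta$.

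\paragraph{Removing the singularity.}
For a convolution kernel $f$, let $[f]$ be the infimum of $\int F$ over the functions $F\ge0$ such that $|f(x)-f(y)|\le F(x)+F(y)$ whenever $|x-y|\le r$. Set $[I]=1$. The definition of $\cD$ gives $\|f\cD g\|\le C\eta\,[f][g]$.

For $i\le2$ we have $|\nabla^iY'(x)|\le Cs^{-2}|x|^{2-d-i}e^{-c|x|/s}$. Let $u\le\vartheta\le1$, and let $Z$ be obtained from $Y'$ by a smooth cutoff that removes a neighbourhood of the origin of radius $\vartheta s$. Then $[Y']\le Cu$ and $[Y'-Z]\le Cu\vartheta$. Since $ku^2=t^{6\epsilon}$,
\[
k^{-1}J\cD J=kZ\cD Z+O(\eta\,t^{6\epsilon}\vartheta).
\]

\paragraph{Spatial averaging.}
Let $\mathbf a(x)=\frac12\int E(x,y)\,(y-x)^{\otimes2}dy$, so that $|\mathbf a|\le\eta r^2$. Taylor's formula gives
\[
kZ\cD Z=kZ\,\nabla\cdot\mathbf a\nabla Z+O(\eta\,t^{6\epsilon}u\,\vartheta^{-C}).
\]
Redefine $\mathbf a$ to be zero on any cell from which a trail travels a distance more than $r/2$ within $t^{1+\epsilon}$ steps, or on which (P4) fails. This changes nothing on the event under consideration. The new field is bounded by $\eta r^2$, has range of dependence $Cr$, and is periodic in law. Let $\bar{\mathbf a}$ be the expectation of its average over a cell, and define
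\[
\Sigma_{n+1}=k(\Sigma_n+\bar{\mathbf a}).
\]
The bound $|\bar{\mathbf a}|\le\eta r^2$ gives \eqref{kappa}.

By Hoeffding's inequality, outside a negligible event the averages of $\mathbf a$ over dyadic cubes of side $\simeq\sqrt{rs}$ are within $\eta r^2t^\delta u^{d/4}\le\eta r^2\sqrt u$ of $\bar{\mathbf a}$. Freeze $\nabla Z$ on each such cube, replace $\mathbf a$ by $\bar{\mathbf a}$, and then replace $Z$ by $Y'$. We find
\[
k^{-1}J\cD J=Y'\,\nabla\cdot k\bar{\mathbf a}\nabla Y'+O\big(\eta\,t^{6\epsilon}(\vartheta+\vartheta^{-C}\sqrt u)\big).
\]
The first term is the derivative of $\Sigma\mapsto Y_\Sigma$ at $k\Sigma_n$ in the direction $k\bar{\mathbf a}$. It equals $Y_{\Sigma_{n+1}}-Y'+O(t^{12\epsilon}\eta^2)$.

Take for $\vartheta$ a small negative power of $k$. Averaging $Y_{\Sigma_{n+1}}$ over the new cells costs $O(t^{-3\beta})$. Using \eqref{lin} and $a\ll\beta\zeta$, we conclude that
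\[
\|W_{t'}-Y_{\Sigma_{n+1}}\|\le\eta k^{-c_1},
\]
where $c_1>0$ does not depend on the choice of the exponents. Since $\beta<c_1$, the right side is at most $\eta'/2$.

\subsection{Propagation of the Poincar\'e inequality}

Let $T$ and $T'=kT$ be consecutive scales. We prove the improved (P3) at scale $T'$, using (P4) at that scale. Here ``long'' means $T'$-long, switches and boxes refer to $T$, and ``recurrent'' means $\tau'$-recurrent. Since $h'\le L$, at least half of the edges of each box are long.

Divide the long trails into \emph{blocks} of length between $\tau'$ and $2\tau'$, by a rule depending only on the pairings. Given a colouring $\sigma$, let $\bar\sigma$ be, on each box, the majority colour of its long edges. We use the following terms:
\begin{itemize}
\item a long edge \emph{deviates} if its colour differs from $\bar\sigma$;
\item an \emph{interface box} is a box adjacent to one with the other value of $\bar\sigma$;
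\item a \emph{cut} is a change of colour between two paired edges;
\item a \emph{contact} is a non-recurrent switch whose edges, which are all long, do not all have the same colour.
\end{itemize}
Let $\con(\rho)$ be the number of contacts in $Q(z,\rho)$, and let
\[
\cN(\rho)=\#\{\text{deviating edges in }Q(z,\rho)\}+L^d\,\#\{\text{interface boxes in }Q(z,\rho)\}.
\]
Finally let $b=\mix_{T'}(\sigma;Q(z,2R'))$. There are at most $db$ cuts in $Q(z,2R')$.

\paragraph{Step 1: oscillation forces contacts.} For $\rho+5R\le2R'$,
\begin{equation}\label{c1}
\cN(\rho)\le Cm\tau\,[\con(\rho+4R)+mb]+\tfrac14\cN(\rho+5R).
\end{equation}
Let $\tilde\sigma=\sigma$ on the long trails. Give each other trail a single colour, namely the value of $\bar\sigma$ at one of its edges. The quantity $\cN$ is locally bounded by $C\Osc_T(\tilde\sigma)$.

Suppose that $\tilde\sigma$ has no mixed site in $Q(y,2R)$. Then (P3) bounds its oscillation on $Q(y,R)$ by $m\tau$, which is much smaller than $\tau'$ and $L^d$. So $\bar\sigma$ is constant there. No edge of $Q(y,R/2)$ deviates, since it would be followed by $\tau'$ deviating edges. We may therefore drop the additive term of (P3), and summing over $y$ gives
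\[
\cN(\rho)\le Cm\tau\,\mix_T(\tilde\sigma;Q(z,\rho+4R)).
\]

A mixed site of $\tilde\sigma$ carries a cut of $\sigma$, or is a contact, or is a recurrent switch. Blocks and short trails have diameter much smaller than $LT^{2a}$. By Lemma~\ref{sparse}(c), at most $T^{-1-\gamma+Ca}\cN(\rho+5R)$ recurrent switches lie within distance $LT^{2a}$ of an interface box. Any other mixed recurrent switch lies on a block along which $\bar\sigma$ is constant and which has a deviating edge. Such a block contains a cut or deviates entirely. There are at most $db+\cN(\rho+5R)/\tau'$ of these blocks, and by Lemma~\ref{sparse}(b) each has at most $Cm$ recurrent switches. This proves \eqref{c1}.

\paragraph{Step 2: enough contacts stay marked.} Outside a negligible event, for all $\sigma$ and all $\rho\le2R'-R$,
\begin{equation}\label{c2}
\con(\rho)\le Ckm\,[1+b+\cN(\rho+R)/\tau'] .
\end{equation}
Condition on $\cF_T$ and on all the pairings. For an integer $l\ge1$, consider the colourings for which the number of cuts in $Q(z,\rho+R)$, plus $\cN(\rho+R)/\tau'$, is at most $l$. They give rise to at most $T^{Cl}$ different sets of contacts in $Q(z,\rho)$, for the following reasons.
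\begin{itemize}
\item The function $\bar\sigma$ is determined by one value and by the at most $Cl$ pairs of adjacent boxes on which it differs.
\item A block with cuts is determined by its cuts and one colour.
\item A block without cuts has the colour that $\bar\sigma$ takes on most of its edges, unless at least half of its edges deviate. There are at most $2l$ exceptions.
\end{itemize}
By \eqref{fresh}, the switches are marked at scale $T'$ independently with probability $1/k$. By Chernoff's bound, outside an event of probability $\sum_lT^{Cl}e^{-ml/8}$, each of these sets with at least $kml$ elements has a proportion at least $1/(2k)$ of marked elements. A marked contact is a switch at scale $T'$, by Lemma~\ref{marks}(a), and so it is counted in $b$. Hence $\con(\rho)\le2kb+kml$, which is \eqref{c2}.

Since $m^2k\tau/\tau'=m^2k^{-\epsilon}$ is small, \eqref{c1} and \eqref{c2} give
\[
\cN(\rho)\le Cm^2k\tau(1+b)+\tfrac12\cN(\rho+5R).
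\]
We iterate this $ck^2$ times and use $\cN\le T^C$, to obtain
\begin{equation}\label{c3}
\cN(3R'/2)\le Cm^2k\tau(1+b).
\end{equation}

\paragraph{Step 3: passing to the larger boxes.}
For a box $B'$ of scale $T'$ meeting $Q(z,R')$, let $A_{B'}$ be the smaller of the two level sets of $\bar\sigma$ in $B'^*$. It is a union of cells of scale $T'$. We have
\[
\Osc_{T'}(\sigma;Q(z,R'))\le C\cN(3R'/2)+d\sum_{B'}|A_{B'}| .
\]
The kernel $Y$ of scale $T'$ is at least $cL'^{-d}$ on $B'^*\times B'^*$, and $\eta'$ is small. By (P4), the kernel $W_{T'}$ therefore sends every point of $A_{B'}$ to $B'^*\setminus A_{B'}$ with probability at least $c$.

So $\sum|A_{B'}|$ is at most $C$ times the mean number of long directed edges whose trail, followed for the time $\min(\mathsf g,\tau')$, ends at the other value of $\bar\sigma$. Such a piece of trail starts on a deviating edge, ends on one, or contains a cut. A given cut lies on at most $2T'$ of these pieces on average. With \eqref{c3},
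\[
\Osc_{T'}(\sigma;Q(z,R'))\le C\cN(3R'/2)+CT'b\le Cm^2k\tau(1+b)\le\tau'(1+b).
\]
Together with the appendix, this completes the proof of Proposition~\ref{step}. \qed

\section{Rigorous derivation of the heat equation}\label{S5}

\subsection{Repairing the bad regions}

\begin{proof}[Proof of Proposition \ref{all}]
Fix $J$ with $(1+a)^J\ge100d/\delta$, and put $\delta'=\delta(1+a)^{-2J}/30$. For $n\le2J$, the result follows from Proposition~\ref{step} and a union bound.

Let $n>2J$, assume the result for smaller indices, and put $S=T_{n-J}$. Tile $\ZZ^d$ by cubes of side $S^4$. A tile is \emph{bad} if some scale in $[S^{1/2},S]$ fails to be good at one of its sites. This event depends only on the $3^d$ tiles equal or adjacent to it, which we call its neighbours. It has probability at most $\varpi=\exp(-S^{\delta'/3})$. We consider the $N\le T_n^{5d}$ tiles that meet $Q(z,T_n^4)$.

For a set $A$ of tiles, let $\omega^A$ be obtained from the configuration $\omega$ by substituting an independent copy on $A$. A tile is \emph{dangerous} if, for some set $A$ of its neighbours, the conditional probability given $\omega$ that it is bad in $\omega^A$ exceeds $\sqrt\varpi$. By Markov's inequality, a tile is dangerous with probability at most $C\sqrt\varpi\ll1/N$. These events have finite range of dependence. So, with $K=S^{\delta/20}$, there are at most $K$ dangerous tiles outside an event of probability $e^{-cK}$.

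Let $\mathcal A$ be the set of all neighbours of dangerous tiles. Given $\omega$, every tile is bad in $\omega^{\mathcal A}$ with probability at most $\sqrt\varpi$. For a non-dangerous tile this holds by definition. For a dangerous one it holds because all its neighbours have been resampled. Hence $\omega^{\mathcal A}$ has no bad tile with conditional probability at least $1/2$.

For each fixed $A$, the configuration $\omega^A$ has law $\PP$. Apply Proposition~\ref{step} to the scales $T_{n-J+1},\dots,T_n$. The probability that $\omega^A$ has no bad tile, while $T_n$ is not very good at $z$ in $\omega^A$, is at most $T_n^C\exp(-S^{\delta/10})$.

If $\#A\le3^dK$, then $\omega$ and $\omega^A$ differ at fewer than $T_n^{\delta/4}$ sites, so Lemma~\ref{stable} applies. Summing over these sets $A$ gives
\[
\PP(T_n\text{ is not good at }z)\le e^{-cK}+2N^{3^dK+1}T_n^C\exp(-S^{\delta/10})\le\exp(-T_n^{\delta'}).\qedhere
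\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\paragraph{Proof of (i).} Write $\tau_n=T_n^{1+\epsilon}$. Where $T_n$ is good, a closed trail with length in $[\tau_n,\tau_{n+1})$ contains a switch, and this switch is $\tau_{n+1}$-recurrent. By Lemma~\ref{sparse}(c), such trails cover a proportion at most $T_n^{-\gamma/2}$ of the edges of $Q(0,T_n^2/2)$. By stationarity and Proposition~\ref{all},
\[
\PP(\tau_n\le\Lambda(e)<\tau_{n+1})\le2T_n^{-\gamma/2}.
\]
The coupling in the appendix gives $\PP(\Lambda(e)<\tau_0)\le p^{1/2}$. Summing these bounds proves (i).

\paragraph{Proof of (ii) and (iii).} By \eqref{kappa}, $\kappa_n$ converges to a matrix $\kappa$ with $|\kappa-\kappa_BI|\le p^c\kappa_B$. Given an integer $N$, choose $t=T_n$ with $T_{n+1}\le N^2<T_{n+2}$. Then $t^a\le N^2/t\ll t^{3a}$.

Let $\widetilde X$ be the polygonal path whose value at time $lt/N^2$ is $N^{-1}$ times the centre of the cell of $X^e_{\mathsf g_1+\dots+\mathsf g_l}$. Fix a countable convergence-determining class of bounded functionals, each depending on a bounded time interval. By Proposition~\ref{all} and the Borel--Cantelli lemma, almost surely the following holds for all large $N$: the scales in $[t^{1/2},t]$ are good on $Q(0,t^3)$, and Proposition~\ref{markov}(b) holds for any given functional of the class, evaluated on $\widetilde X$, from every cell within distance $O(N)$ of the origin.

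By (P4), we may then replace $W_t$ by the cell average of $Y_{\Sigma_n}$, at a cost of at most $t^{3a}\eta\to0$. The resulting chain is a symmetric random walk. Its steps have covariance $2t(\kappa+o(1))$ and exponential tails on the scale $\sqrt{t/p}$. By Donsker's theorem, when $e$ is a uniform $t$-long edge of a cell near $Nx$, the law of $\widetilde X$ converges to that of $x+\sqrt{2\kappa}\,\mathsf B$, locally uniformly in $x$.

By (P1), with probability tending to one the particle moves by at most $\sqrt{t/p}\;t^{3\epsilon}=o(N)$ between any two consecutive sampling times. By the law of large numbers, $\mathsf g_1+\dots+\mathsf g_l=lt+o(N^2)$ uniformly in $l=O(N^2/t)$, in probability. So $N^{-1}X^e_{N^2\cdot}$ has the same limit as $\widetilde X$.

The trails that are not $t$-long have diameter $o(N)$, and they give constant paths in the limit. By the ergodic theorem, the proportion of $t$-long edges in any macroscopic cube tends to $\theta$. This proves \eqref{quenched} with a matrix $\kappa$.

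Now take expectations in \eqref{quenched}, with $F$ depending only on the increments of the path. By stationarity, the law of $N^{-1}(X^e_{N^2\cdot}-X^e_0)$, averaged over the direction of $e$, converges to the mixture of the law of $\sqrt{2\kappa}\,\mathsf B$, with weight $\theta$, and of the zero path. The symmetries of the lattice force $\kappa$ to be scalar, and the limit is then the same for each direction. The closed trails have probability $1-\theta$ and converge to the zero path. This proves (iii). \qed

\section{Conclusion}

For the Lorentz lattice gas in dimension $d\ge3$, at any sufficiently small fixed density, most trajectories are infinite and the heat equation holds in almost every configuration. By \eqref{kappa}, the corrections to the diffusion coefficient from recollisions are summable over the scales. The value \eqref{kB} given by the linear Boltzmann equation is therefore the leading term of the true coefficient.

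The lattice is used in an essential way: a mirror is crossed by at most $d$ strands, so it can be resampled without disturbing any other trajectory. A hard sphere is hit by a continuum of trajectories, and the argument does not extend to that case as it stands. Large densities and the planar model are also outside its scope.

\appendix
\section{The initial scales}

At scale $T_0=1/p$ every mirror is a switch and the links are straight. The improved (P1) follows from Lemma~\ref{marks}(a). It remains to prove the improved (P2) for $T\le p^{-1-2\alpha}$, (P4) for $T\le p^{-1-2\zeta}$, and (P3) for $T=T_0$. In this appendix a \emph{line} is parallel to a coordinate axis.

\subsection{Recollisions}

The rank of a union of arcs in $H_T$ is at most its rank in $H_{T_0}$. Specify each arc by a root or a mirror on an earlier arc, together with an edge there, and extend it by $T^{1+\gamma}$ steps on both sides. By Lemma~\ref{marks}, the extended arcs and $\Delta$ contain at most $n=p^{-4\alpha}$ mirrors. So there are at most $p^{-10\alpha m}$ descriptions.

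Fix one, and reveal $\Delta$ and then the arcs, site by site. A newly found mirror is a \emph{coincidence} if it lies on a line through an earlier mirror, other than the line being followed. At most $Cn^2+CnT^{(1+\gamma)/d}\le p^{-1/2}$ of the examined sites can produce a coincidence. Hence $u=m/(5d)$ coincidences occur with probability at most $p^{u/2}$. The sum over all descriptions is negligible.

The rank in $H_{T_0}$ is at most the rank of the incidence graph between the mirrors found and the lines through them. The latter rank increases only at a coincidence or at a root outside $\Delta$, and then by less than $d$. It is therefore at most $d(u+\sqrt m)\le m/4$.

\subsection{The transition kernel}

Run the Boltzmann walk for $\tau$ steps, and count its starting site as a scattering site. With overwhelming probability it scatters at most $n=p^{-3\zeta}$ times. So it has a coincidence with probability at most $Cn^2p\le p^{1/2}$.

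In a history without coincidence, no edge is repeated and each scattering site is visited only once. Such a history is at least as likely for the true trail as for the Boltzmann walk. The two can thus be coupled so that, with probability at least $1-p^{1/2}$, they agree for $\tau$ steps and the trail is long.

Let $\nu$ be the law of the displacement of the Boltzmann walk at a geometric time of mean $T$. Its straight runs have independent geometric lengths, which are independent of their number and directions. A sum of $l$ such lengths is unimodal, with maximal probability at most $Cp/\sqrt l$. Conditioning on the directions, we get
\[
\|\nu-\nu(\cdot+y)\|_1\le C|y|/L+C/(pT).
\]
Split the walk at its successive scatterings into a fixed direction. The pieces are independent and, apart from the first, identically distributed, with exponential tails on the scale $1/p$. By the Berry--Esseen theorem, $\nu$ and $Y_{T\kappa_BI}$ agree on all rectangles up to $C(pT)^{-c}$. Comparing them on cubes of side $(pT)^{-c'}L$ and using the last display, we find that they are within $C(pT)^{-c''}$ in $L^1$, once $\nu$ is spread over unit cubes. Here $c''>0$ does not depend on the choice of the exponents.

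It remains to pass from averages to a fixed configuration. Consider the proportion of long edges in a cell, each weighted by its probability of ending in a given set of cells. This quantity depends on $C\tau^d$ sites, and each site changes it by at most $C\tau h^{-d}$. We have $\tau^{d+2}h^{-2d}\le p^{d-2-C\zeta}$. By McDiarmid's inequality, the quantity is within $p^{1/4}$ of its mean outside an event of probability $\exp(-p^{-1/3})$. Only $p^{-C\zeta}$ cells can be reached, so we may take a union bound over all sets of them.

Since $\beta<c''$, the improved (P4) follows for $T>T_0$. For $T=T_0$ only the proportion of long edges matters, because $\eta/2=2$.

\subsection{The Poincar\'e inequality}

Fix a cube of side $\ell=m^2/p$ and a colouring. Let $b$ be the number of mixed sites in the cube, and let $\cN$ be the number of its edges with the minority colour. Call $x$ a \emph{contact} if the $d$ edges with position $x$ do not all have the same colour, and let $\con$ be the number of contacts in the cube. A contact that is a mirror is mixed, and so is any site where the colour changes along a line.

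Join the positions of two uniformly chosen edges of the cube by $d$ runs parallel to the axes. If the two colours differ, then an endpoint of a run is a contact, or one of the lines used changes colour. Hence
\[
\cN\le C(\con+\ell b).
\]
A colouring of the cube is determined by its changes of colour along lines, one colour on each line with a change, the majority colour, and the list of the at most $\cN/\ell$ lines entirely of the minority colour. The Chernoff and union bounds that gave \eqref{c2} now show that, outside a negligible event, every colouring satisfies
\[
\con\le Cmp^{-1}(1+b+\cN/\ell).
\]
Together, these bounds give $\cN\le C\ell b+C\ell/m$. If $b=0$, then $\cN$ is a multiple of $\ell$ and must vanish. So $\cN\le C\ell b$ in all cases.

Every $B^*$ is contained in a member of a boundedly overlapping family of such cubes. Summing over this family proves the improved (P3), since $C\ell\le\tau$.

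\end{document}
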